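\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rmk}{Remark}

\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bN{\mathbb N}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\fk{\mathfrak k}\def\fn{\mathfrak n}\def\fv{\mathfrak v}\def\fz{\mathfrak z}
\def\lan{\langle}\def\ran{\rangle}\def\inv{^{-1}}\def\trans{\,{}^t}
\newcommand{\moy}{\mathbin{\#}}

\begin{document}

\title[Schwartz extensions of spherical transforms]
{Schwartz extensions of spherical transforms\\ on nilpotent Gelfand pairs:\\ a proof without classification}
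\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 43A90; Secondary: 22E30, 43A85}
\keywords{Gelfand pairs, Spherical transform, Schwartz functions, Moyal product}

\begin{abstract}
Let $(N,K)$ be a nilpotent Gelfand pair in which $K$ acts with rank one on the centre of $\fn$ and irreducibly on its complement. Fischer, Ricci and Yakimova proved that the spherical transforms of $K$-invariant Schwartz functions are exactly the restrictions of Euclidean Schwartz functions to the embedded spectrum. Their proof relies on the classification of these pairs and on the computation of their invariants.

We give a short proof, by induction on dimension, which needs neither. It does not use the two hypotheses on $K$, so the conclusion holds for every nilpotent Gelfand pair.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a compact group acting by automorphisms on a connected and simply connected nilpotent Lie group $N$. One calls $(N,K)$ a {\it nilpotent Gelfand pair} (n.G.p.) when $K$-invariant integrable functions on $N$ commute under convolution.

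Choose formally self-adjoint generators $\cD=(D_1,\dots,D_d)$ of $\bD(N)^K$, the algebra of differential operators invariant under $K$ and under left translations. Labelling each bounded spherical function by its eigenvalues turns the Gelfand spectrum into a closed set $\Sigma_\cD\subset\bR^d$ \cite{FeRu}. The question is whether the spherical transform $\cG$ gives an isomorphism of Fr\'echet spaces
\begin{equation}\label{S}
\cS(N)^K\cong\cS(\Sigma_\cD)=\cS(\bR^d)/\{g: g=0\text{ on }\Sigma_\cD\}\ .
\end{equation}
With $\|\cdot\|_{(p)}$ denoting the Schwartz norms, the two halves of \eqref{S} are the following.
\begin{equation}\label{multiplier}
\begin{aligned}
&\text{\it There is a continuous linear map $\cK:\cS(\bR^d)\to\cS(N)^K$}\\
&\text{\it such that $\cG(\cK g)=g$ on $\Sigma_\cD$.}
\end{aligned}
\end{equation}
\begin{equation}\label{control}
\begin{aligned}
&\text{\it For each $p$ there are $q$ and $C$ such that, for all $F\in\cS(N)^K$,}\\
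&\text{\it $\cG F$ has an extension $u\in\cS(\bR^d)$ with $\|u\|_{(p)}\le C\|F\|_{(q)}$.}
\end{aligned}
\end{equation}
The map $\cK$ is unique, because $\cG$ is injective.

Statement \eqref{multiplier} is known for all pairs \cite{ADR2,FiRi}, and the difficulty lies in \eqref{control}. It was settled for Heisenberg groups in \cite{ADR1,ADR2}, and for the free two-step group on three generators in \cite{FiRi}. The main theorem of Fischer, Ricci and Yakimova in \cite{FRY1} establishes it when the generic $K$-orbits in the centre $\fz$ of $\fn$ have codimension one and $K$ is irreducible on a complement $\fv$ of $\fz$. Our purpose is to give a simple proof of that theorem. The argument turns out to require no assumption on the pair.

\begin{theorem}\label{main}
For every n.G.p.\ and every $\cD$, the map $\cK$ is onto, and \eqref{control} and \eqref{S} hold. In particular, they hold when $\fz$ is rank-one and $\fv$ is irreducible.
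\end{theorem}

The proof in \cite{FRY1} reduces the problem to twelve cases drawn from Vinberg's classification. It computes the invariants of each pair and of a quotient pair, and derives a Taylor formula from their explicit form. It concludes with an extension result from \cite{ADR2}, which itself depends on the classification of multiplicity-free actions. Later work builds on the rank-one theorem. In \cite{FRY3} it is the starting point for all pairs with $\fv$ irreducible. In \cite{FRY4} an inductive scheme is set up, conditional on a Hadamard-type formula which is checked case by case, for Vinberg's pairs, in \cite{FRY2}. To our knowledge, the general statement, conjectured in \cite{FiRi,FRY1}, had not been proved.

We keep the outline of these papers: first match a Taylor series on the singular set, then treat the flat remainder. This outline comes from \cite{G,ADR1,ADR2}. We also borrow interpolation by bump functions on a lattice from \cite{ADR1,ADR2}, and the use of slices from \cite{FRY3,FRY4}. Two changes remove the case analysis.
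\begin{enumerate}
\item[(i)] The Fourier transform turns convolution into a Moyal product, whose skew form is linear in the central frequency $\zeta$. We allow an additional {\it constant} symplectic summand (Section \ref{systems}). The larger class is stable under freezing the product at $\zeta=0$ and under passing to a slice of the sphere $|\zeta|=1$. Hence one induction handles both the Taylor series and the remainder.
\item[(ii)] When only the constant summand is left, Schwarz's theorem gives the Taylor terms as pointwise products. Lagrange interpolation at a bounded number of lattice points converts them into Moyal products (Lemma \ref{product}). The lattice is provided by the Casimir operators of $K$.
\end{enumerate}

Apart from textbook material, we quote two results, both of which are also inputs of \cite{FRY1}: statement \eqref{multiplier} and Schwarz's theorem on smooth invariants. The Heisenberg case is not assumed, and $K$ need not be connected.

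\section{Preliminary facts}

\subsection{Spherical transform and multipliers}

We identify $N$ with $\fn$ by the exponential map, and refer to \cite{BJR} and \cite[Section 2]{FRY4} for generalities. A pair $(N,K)$ is a n.G.p.\ if and only if $\bD(N)^K$ is commutative, and then $N$ has step at most two. If $\varphi_\xi$ is the spherical function with eigenvalues $\xi\in\Sigma_\cD$, then $\cG F(\xi)=\int_NF(x)\varphi_\xi(x\inv)\,dx$.

Let $\Pi$ be a unitary representation of $N$, and $e\ne0$ a smooth vector with $d\Pi(D_j)e=\xi_je$ for all $j$. A $K$-invariant joint eigenfunction of $\cD$ is determined by its eigenvalues and its value at the identity. Therefore $\xi\in\Sigma_\cD$ and $\int_K\Pi(kx)e\,dk=\varphi_\xi(x)e$, so that
\begin{equation}\label{eigen}
\int_NF(x)\Pi(x\inv)e\,dx=\cG F(\xi)\,e\ ,\qquad F\in L^1(N)^K\ .
\end{equation}

The next result is a consequence of Hulanicki's theorem \cite{H}. It is stated in this form in \cite[Section 2.4]{FRY4}.

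\begin{theorem}[\cite{ADR2,FiRi}]\label{hulanicki}
Statement \eqref{multiplier} holds for every n.G.p.\ and every $\cD$.
\end{theorem}

\subsection{Schwartz spaces}\label{schwartz}

Let $K$ act orthogonally on a Euclidean space $X$. A {\it Hilbert basis} is a tuple $\rho=(\rho_1,\dots,\rho_d)$ of real, nonconstant, homogeneous generators of the algebra $\cP(X)^K$ of invariant polynomials.

\begin{theorem}[Schwarz \cite{Sch}; for Schwartz functions, {\cite[Section 6]{ADR2}}]\label{schwarz}
Every $a\in\cS(X)^K$ equals $f\circ\rho$ for some $f\in\cS(\bR^d)$.
\end{theorem}

Suppose that $X=X_1\times X_2$ and that each $\rho_j$ is homogeneous in $x_1$. Expand $f$ in those variables $\xi_j$ for which $\rho_j$ has positive degree in $x_1$. This shows that the term of degree $n$ in the Taylor series of $a$ at $x_1=0$ is a finite sum
\begin{equation}\label{taylor}
\sum_ip_i(x)\,f_i\big(\rho(0,x_2)\big)\ ,
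\end{equation}
where $f_i\in\cS(\bR^d)$ and $p_i\in\cP(X)^K$ is homogeneous of degree $n$ in $x_1$.

A smooth map is {\it tempered} if all its derivatives have polynomial growth. The following is a variant of \cite[Lemma 3.1]{ADR2}.

\begin{lemma}\label{compose}
Let $h:\bR^d\to\bR^{l}$ be tempered, and suppose that $|\xi|\le C(1+|h(\xi)|^2)^k$ on a set $E\subset\bR^d$. Then, for $g\in\cS(\bR^{l})$, the function $g\circ h$ agrees on $E$ with an element of $\cS(\bR^d)$.
\end{lemma}

\begin{proof}
Multiply $g\circ h$ by $\chi\big(\xi/(1+|h(\xi)|^2)^k\big)$, where $\chi\in C_c^\infty(\bR^d)$ equals $1$ on the ball of radius $C$. On the support of this factor, rapid decay in $|h(\xi)|$ implies rapid decay in $|\xi|$.
\end{proof}

We also need two standard properties of Fr\'echet spaces $Y,Y'$.
\begin{enumerate}
\item[(B)] (Borel's lemma.) Every formal power series on $\bR^l$ with coefficients in $Y$ is the Taylor series at $0$ of a function in $C_c^\infty(\bR^l,Y)$.
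\item[(L)] Let $\cS_+(Y)$ be the space of Schwartz functions $\bR\to Y$ vanishing for $r\le0$. A continuous linear surjection $Y\to Y'$ induces a surjection $\cS_+(Y)\to\cS_+(Y')$.
\end{enumerate}
For (L), substitute $t=r-r\inv$ and expand in Hermite functions of $t$. This identifies $\cS_+(Y')$ with the rapidly decreasing sequences in $Y'$. Such a sequence is the product of a rapidly decreasing scalar sequence and a null sequence, and null sequences lift by the open mapping theorem.

\subsection{Weyl calculus}

See \cite[Chapters 1, 2]{Fo} for what follows. A skew-symmetric operator $J$ on a Euclidean space $V$ defines the Moyal product
$$
(a\moy b)(\omega)=\exp\Big(-\frac i2\lan J\nabla_\omega,\nabla_{\omega'}\ran\Big)a(\omega)b(\omega')\Big|_{\omega'=\omega}\ .
$$
For us one factor will always be a polynomial, and the other a polynomial or a Schwartz function. The exponential series is then a finite sum.

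A {\it representation} of $(V,J)$ is an irreducible, strongly continuous family of unitary operators with $U(v)U(v')=e^{\frac i2\lan Jv,v'\ran}U(v+v')$. It quantises symbols by the rule $\pi(e^{i\lan\cdot,v\ran})=U(v)$. This rule extends to Schwartz symbols by integration, and to polynomials by differentiation on smooth vectors.
\begin{enumerate}
\item[(W1)] One has $\pi(a\moy b)=\pi(a)\pi(b)$. Real symbols give symmetric operators, and Schwartz symbols give bounded ones. A symbol is determined by its images in all representations.
\item[(W2)] (Stone--von Neumann.) Each $\pi$ is obtained by fixing the component of $\omega$ in $\ker J$ and quantising the other variables on Fock space. In particular, $\pi(|\omega|^2)$ is a harmonic oscillator plus a constant, and its eigenspaces are finite-dimensional.
\item[(W3)] If $J=TJ'\trans T$ with $T$ invertible, then $a\mapsto a\circ T$ takes the product for $J$ to the product for $J'$. Representations correspond by $\pi(a)=\pi'(a\circ T)$.
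\end{enumerate}

\section{Commutative systems}\label{systems}

\subsection{Definition}

\begin{definition}
A {\it system} consists of a compact Lie group $K$ acting orthogonally on Euclidean spaces $Z,V_0,W$, and of a $K$-equivariant family of skew-symmetric operators
$$
J_\zeta=A_\zeta\oplus B\quad\text{on}\quad V=V_0\oplus W\ ,\qquad\zeta\in Z\ ,
$$
where $A_\zeta$ is linear in $\zeta$, and $B$ is constant and invertible. Symbols $a(\zeta,\omega)$ on $X=Z\times V$ are multiplied, for each $\zeta$, by the Moyal product of $J_\zeta$. The system is {\it commutative} if $(\cP(X)^K,\moy)$ is commutative. Its {\it size} is $\dim Z+2\,\dim V_0$.
\end{definition}

Groups give the systems with $W=0$. Indeed, let $\fn=\fv\oplus\fz$ be an orthogonal splitting, invariant under $K$, with $\fz$ central and $[\fn,\fn]\subset\fz$. Take $Z=\fz$, $V_0=\fv$ and $\lan A_\zeta v,v'\ran=\lan\zeta,[v,v']\ran$. The irreducible representations of $N$ are $\Pi(v,z)=e^{i\lan\zeta,z\ran}U(v)$, with $U$ a representation of $(\fv,A_\zeta)$. Let $\hat F$ be the Euclidean Fourier transform, and for a polynomial $p$ put $D_pf(x)=p(-i\nabla_y)f(xy)|_{y=0}$. Then
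\begin{equation}\label{dictionary}
\int_NF(x)\Pi(x\inv)\,dx=\pi\big(\hat F(\zeta,\cdot)\big)\ ,\qquad d\Pi(D_p)=\pi\big(p(\zeta,\cdot)\big)\ .
\end{equation}
Thus $p\mapsto D_p$ identifies $(\cP(X)^K,\moy)$ with $\bD(N)^K$, and the system is commutative exactly when $(N,K)$ is a n.G.p.

\subsection{Functional calculus}

Fix a commutative system and a Hilbert basis $\rho$ on $X$ whose elements are separately homogeneous on $Z$, $V_0$ and $W$. The top-degree part of $p\moy q$ in $\omega$ is that of $pq$. By induction on this degree, the Moyal monomials $\rho^{\#\alpha}$, $\alpha\in\bN^d$, span $\cP(X)^K$.

An {\it eigenvector at $\zeta$}, with eigenvalue $\xi\in\bR^d$, is a smooth vector $e\ne0$ in a representation $\pi$ of $(V,J_\zeta)$ such that $\pi(\rho_j(\zeta,\cdot))e=\xi_je$ for all $j$. The operators $\pi(\rho_j(\zeta,\cdot))$ are symmetric, and commute with each other and with $\pi(|\omega|^2)$. By (W2), every representation has an orthonormal basis of eigenvectors.

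We say that a symbol $a$ {\it acts by $g(\xi)$ at $\zeta$} if $\pi(a(\zeta,\cdot))e=g(\xi)e$ for every eigenvector $e$ at $\zeta$, where $\xi$ is the eigenvalue of $e$. By (W1), this condition determines $a(\zeta,\cdot)$.

\begin{proposition}\label{calculus}
For $g\in\cS(\bR^d)$ there is a unique $\kappa g\in\cS(X)^K$ acting by $g(\xi)$ at every $\zeta$. The map $\kappa$ is linear and continuous, and
\begin{equation}\label{module}
\kappa(\xi^\alpha g)=\rho^{\#\alpha}\moy\kappa g\ .
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde N=V\oplus(Z\oplus\bR)$ be the group defined by the linear family $A_\zeta\oplus\lambda B$, where $K$ fixes $\lambda\in\bR$. The $\rho_j$ commute for $\lambda=1$. By (W3) and homogeneity on $W$ they commute for $\lambda>0$, and therefore for all $\lambda$. So $(\tilde N,K)$ is a n.G.p., with generators $D_{\rho_1},\dots,D_{\rho_d},D_\lambda$.

Apply Theorem \ref{hulanicki} to $g(\xi)\chi(\lambda)$, where $\chi\in C_c^\infty(\bR)$ and $\chi(1)=1$. Let $\kappa g$ be the Fourier transform of the resulting function, evaluated at $\lambda=1$. It acts by $g(\xi)$ in view of \eqref{eigen} and \eqref{dictionary}. Uniqueness gives \eqref{module}.
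\end{proof}

\begin{lemma}\label{coefficients}
Let $q$ be a smooth $K$-invariant symbol, compactly supported in $\zeta$ and polynomial of bounded degree in $\omega$. Then there is a tempered function $h$, real if $q$ is real, such that $q$ acts by $h(\xi)$ at every $\zeta$. Any two such symbols commute.
\end{lemma}

\begin{proof}
Multiply $q$ by a radial cutoff equal to $1$ near $\omega=0$, and apply \eqref{taylor} with $x_1=\omega$. This gives $q=\sum_ip_i\,f_i(\rho(\zeta,0))$ with $p_i\in\cP(X)^K$, whence the last assertion. Each $p_i$ acts by a polynomial in $\xi$. On an eigenvector at $\zeta$, the number $\rho_j(\zeta,0)$ equals $\xi_j$ if $\rho_j$ is independent of $\omega$, and it is $0$ otherwise. This gives $h$. If $q$ is real, its eigenvalues are real and we may take the real part of $h$.
\end{proof}

Theorem \ref{main} will follow from the case $W=0$ of the next statement.

\begin{theorem}\label{onto}
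For every commutative system, $\kappa:\cS(\bR^d)\to\cS(X)^K$ is onto.
\end{theorem}

We argue by induction on the size. {\it From now on we fix a commutative system, and assume Theorem~\ref{onto} for all systems of smaller size.} For size zero nothing is assumed.

\section{A Geller-type expansion at $\zeta=0$}

\begin{proposition}\label{jet}
For every $a\in\cS(X)^K$ there is $g\in\cS(\bR^d)$ such that $a-\kappa g$ vanishes to infinite order at $\zeta=0$.
\end{proposition}

If $Z=0$, this is to be read as $a=\kappa g$.

\subsection{Tools for the proof of Proposition \ref{jet}}

In this subsection $V_0=0$. The product does not depend on $\zeta$, and there is only one representation $\pi$. The polar decomposition of $B$ gives an invariant complex structure on $W$, so $K$ acts by linear substitutions on the polynomials $\bC[w]$ of the Fock model. Moreover, $\pi$ is equivariant, and maps $\cP(W)$ bijectively onto the differential operators on $\bC[w]$ with polynomial coefficients.

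Any endomorphism of the space of polynomials of degree at most $m$ is the restriction of such an operator. Averaging over $K$, we see that the $K$-endomorphisms of this space commute. As in \cite{C,BJR}, it follows that
$$
\bC[w]=\bigoplus_\tau P_\tau\ ,
$$
with the $P_\tau$ irreducible and pairwise inequivalent. Each $P_\tau$ consists of homogeneous polynomials of some degree $|\tau|$.

An invariant symbol $b$ on $W$ acts on $P_\tau$ as a scalar $b[\tau]$. If $b$ is a polynomial, $b[\tau]$ has polynomial growth in $|\tau|$. If $b$ is Schwartz, $b[\tau]$ decreases rapidly, because the product of $\pi(b)$ with any power of the Euler operator has a Schwartz symbol and so is bounded.

\begin{lemma}\label{lattice}
There are $c_1,\dots,c_l\in\cP(W)^K$, with $c_1[\tau]=|\tau|$, such that the points $y_\tau=(c_1[\tau],\dots,c_l[\tau])$ are distinct and lie in $\bZ^l$.
\end{lemma}

\begin{proof}
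First, $\bC[w]$ is multiplicity-free also under the identity component $K^0$ (cf.\ \cite{BJLR}). Indeed, the multiplicities are at most $[K:K^0]$ by Frobenius reciprocity. On the other hand, two independent highest weight vectors $f_1,f_2$ of equal weight would give, for every $m$, the $m+1$ independent highest weight vectors $f_1^jf_2^{m-j}$, again of equal weight.

Let $\Gamma$ be the finite group of automorphisms of the weight lattice induced by the normaliser in $K$ of a maximal torus. It contains the Weyl group of $K^0$. Let $\mu_0$ be the half-sum of the positive roots. Two $K^0$-types, with highest weights $\mu$ and $\mu'$, are conjugate under $K$ if and only if $\mu'+\mu_0\in\Gamma(\mu+\mu_0)$. The $K^0$-types in $P_\tau$ form one conjugacy class. So $\tau$ determines an orbit $\Gamma(\mu+\mu_0)$, and by the first paragraph distinct $\tau$ give distinct orbits.

Since $\Gamma$ acts by integer matrices, its orbits are separated by finitely many invariant polynomials with rational coefficients. After clearing denominators, they take integer values at all the points $\mu+\mu_0$. By the Harish-Chandra isomorphism \cite[Chapter V]{Kn}, these values are the eigenvalues of central elements of the enveloping algebra of $\fk_\bC$. Such elements act on $\bC[w]$ as differential operators with polynomial coefficients. Being scalar on each $P_\tau$, these operators commute with $K$. Let $c_2,\dots,c_l$ be their symbols, and $c_1$ the symbol of the Euler operator.
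\end{proof}

\begin{lemma}\label{product}
Let $b\in\cS(W)^K$, and let $p\in\cP(X)^K$ be homogeneous of degree $n$ in $\zeta$. Then the pointwise product $pb$ is a finite sum
$$
pb=\sum_\gamma p_\gamma\moy(\kappa g_\gamma)(0,\cdot)\ ,
$$
with $g_\gamma\in\cS(\bR^d)$ and $p_\gamma\in\cP(X)^K$ homogeneous of degree $n$ in $\zeta$.
\end{lemma}

\begin{proof}
Let $k$ be the degree of $p$ in $\omega$, and $H$ the space of polynomials on $W$ of degree at most $k$. For a linear function $\ell$ on $W$ we have $\ell f=\frac12(\ell\moy f+f\moy\ell)$. Iterating, we find $u_i\in\cP(X)$ and $v_i\in H$ with
$$
pf=\sum_iu_i\moy f\moy v_i\ ,\qquad f\in\cS(W)+\cP(W)\ .
$$
Consequently, for every value of the parameter $\zeta$,
\begin{equation}\label{local}
\pi(f)=0\ \text{ on }\pi(H)P_\tau\quad\Longrightarrow\quad\pi(pf)=0\ \text{ on }P_\tau\ .
\end{equation}

Write $\pi(H)P_\tau=\bigoplus_{\sigma\in\Lambda_\tau}P_\sigma$. For $\sigma\in\Lambda_\tau$, the degrees $|\sigma|$ and $|\tau|$ differ by at most $k$. As $\pi(H)P_\tau$ is a quotient of $H\otimes P_\tau$, the module $P_\tau$ occurs in $H^*\otimes P_\sigma$, so $\dim P_\sigma\ge\dim P_\tau/\dim H$. It follows that $\Lambda_\tau$ has at most $m=(\dim H)^2$ elements, whatever $\tau$ is.

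The polynomial
$$
\sum_{\sigma\in\Lambda_\tau}b[\sigma]\prod_{\sigma'\in\Lambda_\tau\setminus\{\sigma\}}\frac{\lan y-y_{\sigma'},y_\sigma-y_{\sigma'}\ran}{|y_\sigma-y_{\sigma'}|^2}\ =\ \sum_{|\gamma|<m}t_\gamma(\tau)\,y^\gamma
$$
takes the value $b[\sigma]$ at $y_\sigma$ for each $\sigma\in\Lambda_\tau$. The denominators are at least $1$, the $y_\sigma$ grow polynomially, and the $b[\sigma]$ decrease rapidly. Hence $t_\gamma(\tau)$ decreases rapidly in $|\tau|$. Apply \eqref{local} to $f=b-\sum_\gamma t_\gamma(\tau)c^{\#\gamma}$. With $p_\gamma$ the pointwise product of $p$ and $c^{\#\gamma}$, we get
$$
\pi(pb)=\sum_{|\gamma|<m}t_\gamma(\tau)\,\pi(p_\gamma)\quad\text{on }P_\tau\ .
$$

The nonzero vectors in $P_\tau$ are eigenvectors at $\zeta=0$, with a common eigenvalue $\xi_\tau$. It remains to find $g_\gamma\in\cS(\bR^d)$ with $g_\gamma(\xi_\tau)=t_\gamma(\tau)$ for all $\tau$. If $\chi$ is a bump function of small support with $\chi(0)=1$, then $\sum_\tau t_\gamma(\tau)\chi(y-y_\tau)$ is in $\cS(\bR^l)$ and equals $t_\gamma(\tau)$ at $y_\tau$. Each $c_i$ is a Moyal polynomial in $\rho$, so $y_\tau=h(\xi_\tau)$ for a real polynomial map $h$. Finally, $|\xi_\tau|$ is polynomially bounded in $|\tau|\le|y_\tau|$. Lemma \ref{compose} now gives $g_\gamma$.
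\end{proof}

\subsection{Proof of Proposition \ref{jet}}

Now $V_0$ is arbitrary. Let $n_j$ be the degree of $\rho_j$ in $\zeta$, and put $[\alpha]=\sum_j\alpha_jn_j$. Write $\xi=(\xi',\xi'')$, where $\xi''$ collects the variables with $n_j>0$. Define
\begin{align*}
\cI_n&=\{a\in\cS(X)^K:\ \partial_\zeta^\beta a(0,\cdot)=0\text{ for }|\beta|<n\}\ ,\\
\cJ_n&=\operatorname{span}\{\xi^\alpha g:\ [\alpha]\ge n,\ g\in\cS(\bR^d)\}\ .
\end{align*}
By Taylor's formula, $g\in\cJ_n$ if and only if the expansion of $g$ at $\xi''=0$ contains only monomials with $[\alpha]\ge n$. By \eqref{module}, $\kappa\cJ_n\subset\cI_n$. We claim that
\begin{equation}\label{step}
\cI_n\subset\kappa\cJ_n+\cI_{n+1}\ .
\end{equation}

Granting this, choose successively $g_n\in\cJ_n$ so that $a-\kappa(g_0+\dots+g_n)\in\cI_{n+1}$. By (B), applied in the variables $\xi''$, there is $g\in\cS(\bR^d)$ with $g-(g_0+\dots+g_n)\in\cJ_{n+1}$ for all $n$. Then $a-\kappa g$ lies in every $\cI_n$, as required.

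To prove \eqref{step}, let $a\in\cI_n$.

\smallskip
{\it Case $V_0=0$.} By \eqref{taylor}, the Taylor term of $a$ of degree $n$ in $\zeta$ is a sum of products $pb$ as in Lemma \ref{product}. Here $\moy$ respects degrees in $\zeta$, so each $p_\gamma$ in that lemma is a combination of the $\rho^{\#\alpha}$ with $[\alpha]=n$. The Taylor term is therefore a finite sum $\sum_{[\alpha]=n}\rho^{\#\alpha}\moy(\kappa g_\alpha)(0,\cdot)$. By \eqref{module}, $a-\kappa\big(\sum\xi^\alpha g_\alpha\big)\in\cI_{n+1}$.

\smallskip
{\it Case $V_0\ne0$.} Let $\moy_0$ be the product on $X$ defined by the constant operator $J_0=0\oplus B$. It involves no derivatives along $V_0$, so it is the product of the system with spaces $(Z\oplus V_0,\,0,\,W)$. This system has smaller size. It is commutative, because the $\moy_0$-commutator of $\rho_i$ and $\rho_j$ is the part of degree $n_i+n_j$ in $\zeta$ of their $\moy$-commutator. Let $\kappa_0$ be its functional calculus, for the same basis $\rho$. By induction, $a=\kappa_0f$ for some $f\in\cS(\bR^d)$.

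We first replace $f$ by an element of $\cJ_n$. Set $Ra(\zeta,\omega)=a(2\zeta,\omega)$ and $Rf(\xi)=f(2^{n_1}\xi_1,\dots,2^{n_d}\xi_d)$. Then $\kappa_0R=R\kappa_0$, since $\moy_0$ is independent of $\zeta$. Also, $R-2^k$ maps $\cJ_k$ into $\cJ_{k+1}$ and $\cI_k$ into $\cI_{k+1}$. Therefore
$$
g=\prod_{0\le k<n}\frac{R-2^k}{2^n-2^k}\,f\qquad\text{satisfies}\qquad g\in\cJ_n\ ,\quad a-\kappa_0g\in\cI_{n+1}\ .
$$

It remains to see that $(\kappa-\kappa_0)\cJ_n\subset\cI_{n+1}$. At $\zeta=0$ the two systems have the same representations, by (W2), so $\kappa$ and $\kappa_0$ agree there. Moreover, each term of $\rho_j\moy b-\rho_j\moy_0b$ contains a factor $A_\zeta$. Thus $\rho^{\#\alpha}\moy\kappa u$ and $\rho^{\#_0\alpha}\moy_0\kappa_0u$ agree modulo $\cI_{[\alpha]+1}$ for every $u\in\cS(\bR^d)$. By \eqref{module}, this is the desired inclusion.\qed

\section{Proof of Theorems \ref{onto} and \ref{main}}

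If $Z=0$, Proposition \ref{jet} already gives Theorem \ref{onto}. Assume that $Z\ne0$, and let $S$ be its unit sphere. We write $\cS(S\times V)$ for the smooth functions whose derivatives all decrease rapidly in $\omega$. Lemma \ref{coefficients} applies to symbols on $S\times V$, which can be extended to $X$ with a radial cutoff in $\zeta$.

\begin{lemma}\label{sphere}
Every $a\in\cS(S\times V)^K$ is the restriction of some $\kappa g$.
\end{lemma}

\begin{proof}
Fix $\theta\in S$, with stabiliser $K'$. Let $Z'=(\bR\theta+\fk\theta)^\perp\subset Z$, and put $\zeta_\eta=(\theta+\eta)/|\theta+\eta|$ for $\eta\in Z'$. Let $\Omega\subset Z'$ be a small ball about $0$. By the slice theorem \cite[Chapter VI]{Br}, $(k,\eta)\mapsto k\zeta_\eta$ is a diffeomorphism of $K\times_{K'}\Omega$ onto an open set $O\subset S$. Hence restriction to the points $\zeta_\eta$ identifies smooth $K$-invariant symbols on $O\times V$ with smooth $K'$-invariant symbols on $\Omega\times V$. By an invariant partition of unity on $S$, it suffices to treat $\psi_0(\zeta)a$, where $\psi_0\in C_c^\infty(O)^K$.

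\smallskip
{\it A smaller system on the slice.} Split $V_0$ orthogonally as $V_0'\oplus V_1$, with $V_0'=\ker A_\theta$, and let $\omega_0',\omega_1$ be the corresponding components of $\omega$. The symbols $|\omega_0'|^2$ and $|\omega_1|^2$ are $K'$-invariant. Cutting them off in $\eta$ and applying Lemma \ref{coefficients}, we see that they commute at each $\zeta_\eta$, $\eta\in\Omega$. Their commutator is $-4i\lan A_{\zeta_\eta}\omega_0',\omega_1\ran$. By linearity, $A_\eta$ preserves $V_0'$ and $V_1$ for all $\eta\in Z'$. We can thus define a system for $K'$, with spaces $(Z',\,V_0',\,V_1\oplus W)$, by
$$
J'_\eta=A_\eta|_{V_0'}\oplus\big(A_\theta|_{V_1}\oplus B\big)\ .
$$
It has smaller size, since $\dim Z'<\dim Z$.

On $V_1$, the operator $M_\eta=A_{\theta+\eta}A_\theta\inv$ is close to the identity and satisfies $M_\eta A_\theta=A_\theta\trans M_\eta$. Its square root, defined by the binomial series, satisfies the same relation. Therefore
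$$
T_\eta=|\theta+\eta|^{-1/2}\big(I_{V_0'}\oplus M_\eta^{1/2}\big)\oplus I_W
$$
is smooth and $K'$-equivariant in $\eta\in\Omega$, and $J_{\zeta_\eta}=T_\eta J'_\eta\trans T_\eta$. By (W3), the map
$$
b\longmapsto b^\flat\ ,\qquad b^\flat(\eta,\omega)=b(\zeta_\eta,T_\eta\omega)\ ,
$$
is a product-preserving bijection from the $K$-invariant symbols over $O$ to the $K'$-invariant symbols of the new system over $\Omega$. Over compact sets of parameters, it preserves the Schwartz class and the polynomials in $\omega$ of each degree. By Lemma \ref{coefficients}, $K'$-invariant polynomials commute for $\eta\in\Omega$, and hence for all $\eta$. So the new system is commutative. Let $\rho'$ be a Hilbert basis for it, and $\kappa'$ its functional calculus.

\smallskip
{\it Return to the sphere.} Take a real $\psi\in C_c^\infty(O)^K$ equal to $1$ on $\operatorname{supp}\psi_0$. By induction, $(\psi a)^\flat=\kappa'g'$ for a Schwartz function $g'$.

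Define $q_j$ by $q_j^\flat=\psi^\flat\rho'_j$. By Lemma \ref{coefficients}, the $q_j$ act by the components of a tempered map $h$, and $\psi_0$ acts by a tempered function $h_0$. By the same lemma in the new system, the symbols $(\psi\rho_j)^\flat$ act by the components of a tempered map $h'$.

Let $e$ be an eigenvector at a point $\zeta_\eta\in\operatorname{supp}\psi_0$, with eigenvalue $\xi$. By (W3), $e$ is also an eigenvector of the new system at $\eta$, with eigenvalue $h(\xi)$. Consequently, $a$ acts on $e$ by $g'(h(\xi))$, and $\xi=h'(h(\xi))$. The last identity allows us to apply Lemma \ref{compose}, which gives $u\in\cS(\bR^d)$ equal to $g'\circ h$ at all these eigenvalues $\xi$. Then $\kappa(h_0u)$ and $\psi_0a$ agree at the points $\zeta_\eta\in\operatorname{supp}\psi_0$, and both vanish at the points of $S$ where $\psi_0=0$. By $K$-invariance, they agree on $S\times V$.
\end{proof}

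\begin{proof}[Proof of Theorem \ref{onto}]
By Proposition \ref{jet}, we may assume that $a\in\cS(X)^K$ vanishes to infinite order at $\zeta=0$. For $r>0$, let $\delta_r$ act on $Z,V_0,W$ by the factors $r^2,r,1$ respectively. Denote also by $\delta_r$ the diagonal dilation of $\bR^d$ given by the degrees of the $\rho_j$, so that $\rho\circ\delta_r=\delta_r\circ\rho$.

Since $a$ is Schwartz and flat at $\zeta=0$, the map $r\mapsto(a\circ\delta_r)|_{S\times V}$ belongs to $\cS_+\big(\cS(S\times V)^K\big)$. By Lemma \ref{sphere} and (L), there is $G\in\cS(\bR\times\bR^d)$, vanishing for $r\le0$, such that $a\circ\delta_r$ acts by $G(r,\xi)$ at all points of $S$. By (W3), $a$ then acts by $G(r,\delta_r\inv\xi)$ at all $\zeta$ with $|\zeta|=r^2$.

The symbol $|\zeta|^2$ acts by a real polynomial $\Delta(\xi)$. Define
$$
g(\xi)=\begin{cases}G(r,\delta_r\inv\xi)\ \text{ with }r=\Delta(\xi)^{1/4}&\text{if }\Delta(\xi)>0\ ,\\ 0&\text{if }\Delta(\xi)\le0\ .\end{cases}
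$$
Differentiating $g$ produces factors bounded by powers of $r+r\inv+|\xi|$. The derivatives of $G$ at $(r,\delta_r\inv\xi)$ decrease rapidly in $r+r\inv+|\delta_r\inv\xi|$, and $|\xi|\le(r+r\inv)^k|\delta_r\inv\xi|$ for some fixed $k$. So, where $\Delta>0$, every derivative of $g$ is $O\big((r+r\inv+|\xi|)^{-m}\big)$ for every $m$. Hence $g\in\cS(\bR^d)$. By construction $a$ acts by $g(\xi)$ at every $\zeta$, including $\zeta=0$, where both vanish. Thus $a=\kappa g$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the system of $(N,K)$, and suppose first that $D_j=D_{\rho_j}$. By \eqref{eigen} and \eqref{dictionary}, $\kappa g$ is the Fourier transform of $\cK g$. So $\cK$ is onto by Theorem \ref{onto}; equivalently, $\cG F$ has a Schwartz extension for every $F\in\cS(N)^K$. For any other $\cD$, the two embedded spectra are related by mutually inverse polynomial maps, and Lemma \ref{compose} gives the same conclusion.

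A continuous linear surjection of Fr\'echet spaces is open. Hence, for each $p$, the image under $\cK$ of $\{u:\|u\|_{(p)}<1\}$ contains a set $\{F:\|F\|_{(q)}\le\varepsilon\}$. This is \eqref{control}, with $C=1/\varepsilon$. Together with \eqref{multiplier}, it gives \eqref{S}.
\end{proof}

\begin{rmk}
For the pairs listed in \cite{FRY1}, the sphere of $\fz$ is a single orbit. When Lemma \ref{sphere} is applied to such a pair, $Z'=0$, and neither the cutoffs nor the maps $T_\eta$ are needed. If $A_\theta$ is invertible, as in nine of the twelve cases, the system on the slice already has size zero.
\end{rmk}

\end{document}
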